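\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Milnor monodromy of real arrangements]
{The Milnor monodromy of real line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32S22; Secondary 32S55, 14P25, 52C30}
\keywords{real line arrangement, Milnor fiber, monodromy,
cyclic cover, Albanese map, sharp pair}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conventions}{Conventions}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}

\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
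\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We study the monodromy on the first cohomology of the Milnor fiber
of an arrangement of real lines with no common point. We prove that
every eigenvalue other than $1$ is simple and has order three or four.
This establishes the vanishing part of the Papadima--Suciu conjecture
for all real arrangements. It also gives the multiplicity bound
expected by Yoshinaga and completes the proof of his conjecture on
arrangements with a sharp pair. We do not decide whether order four
ever occurs. The proof compares the intersection numbers of
holomorphic one-forms on cyclic covers with their periods around the
real chambers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $\A$ be a set of $n$ distinct lines in $\PP^2(\C)$, and let $f$ be
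the product of linear forms defining them. The surface
$F=\{f=1\}\subset\C^3$ is the {\em Milnor fiber} of $\A$.
Multiplication by $e^{2\pi\sqrt{-1}/n}$ acts on $H^1(F,\C)$ with
characteristic polynomial
$$
\Delta_{\A}(t)=(t-1)^{n-1}\prod_{d\mid n,\ d>1}\Phi_d(t)^{e_d},
$$
where $\Phi_d$ is the $d$-th cyclotomic polynomial. We put $e_d=0$ if
$d\nmid n$. This paper is about the exponents $e_d$ under the
following two assumptions:
\begin{itemize}
\item[(1)] $\A$ is {\em essential}, that is, no point lies on all of
its lines, and
\item[(2)] $\A$ is {\em real}, that is, each of its lines is defined
over $\R$.
\end{itemize}
For a pencil of $n\geq3$ lines, every $n$-th root of unity is an
eigenvalue. For essential arrangements, very few eigenvalues are
expected. The following is the vanishing part of
\cite[Conjecture 1.9]{ps}.

\begin{conj}[Papadima--Suciu]\label{conj-ps}
If $\A$ is essential, then $e_d=0$ for every prime power $d\geq5$.
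\end{conj}

For real arrangements, Yoshinaga asked whether $e_d=0$ for all $d\ne3$
and whether $e_d\leq1$ always holds (see \cite{y1} and \cite{y2}). He
conjectured the first assertion for the following class (see also
\cite{bs} and \cite{xy}).

\begin{defn}[Sharp pairs]\label{def-sharp}
Two lines $\ell',\ell''$ of a real arrangement $\A$ form a {\em sharp
pair} if one of the two connected components of
$\PP^2(\R)\setminus(\ell'\cup\ell'')$ contains no intersection point
of lines of $\A$.
\end{defn}

Our main result is as follows. We write $t_m$ for the number of points
lying on exactly $m$ lines of $\A$.

\begin{thm}[Main Theorem]\label{thm-main}
Let $\A$ be an essential real arrangement of $n$ lines. Then:
\begin{itemize}
\item[(i)] $e_2=0$, and $e_d=0$ for every $d\geq5$;
\item[(ii)] $e_3\leq1$ and $e_4\leq1$;
\item[(iii)] $e_4=0$ if $\A$ has a sharp pair, or if $5t_4<2n+24$.
\end{itemize}
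\end{thm}

Parts (i) and (ii) put no restriction on the number of lines or on the
multiplicities of their intersection points. Cutting with a general
real subspace of dimension three changes neither the first cohomology
of the Milnor fiber nor its monodromy, by the Lefschetz theorem. Hence
we obtain:

\begin{cor}\label{cor-rank}
Let $\A$ be the complexification of a central arrangement of $n$ real
hyperplanes of rank at least three. Then
$$
\Delta_{\A}(t)=(t-1)^{n-1}(t^2+t+1)^{e_3}(t^2+1)^{e_4},
\qquad e_3,e_4\in\{0,1\}.
$$
In particular, Conjecture \ref{conj-ps} holds for real arrangements,
and $b_1(F)\leq n+3$.
\end{cor}

\begin{cor}[Yoshinaga's conjecture on sharp pairs]\label{cor-sharp}
If an essential real line arrangement has a sharp pair, then every
eigenvalue of the monodromy on $H^1(F,\C)$ is a cube root of unity.
\end{cor}

\begin{ex}\label{ex-quad}
The six lines joining four general real points have $e_3=1$, so the
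first bound in (ii) is attained. The Hesse arrangement has
$e_2=e_4=2$, and the arrangement $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$ has
$e_3=2$ (see \cite{ps}). Thus (i) and (ii) both fail without
assumption (2).
\end{ex}

\begin{rem}[What is not proved]\label{rem-open}
We do not know whether $e_4=1$ can occur for a real arrangement. This
is the only case of Yoshinaga's two questions that Theorem
\ref{thm-main} leaves open. We do not prove Conjecture \ref{conj-ps}
for arrangements which are not real.
\end{rem}

\begin{say}[Earlier work and the origin of the tools]\label{say-history}
Libgober \cite{lib} showed that $e_d\ne0$ forces every line to contain
a point of multiplicity at least three and divisible by $d$. Papadima
and Suciu \cite{ps} bounded $e_d$ for prime powers $d$ by modular
resonance, and computed $\Delta_{\A}$ when there are only double and
triple points. The modular bound does not give $e_2=0$ for real
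arrangements, as the icosidodecahedral arrangement of \cite{y3} shows.

The computation of $e_d$ from the real chambers is due to Yoshinaga
\cite{y1}, who proved $e_d\leq1$ in the presence of a sharp pair.
Bailet and Settepanella \cite{bs} and Xie and Yu \cite{xy} obtained
partial results on the sharp pair conjecture. We understand that
\cite{xy} covers eigenvalues of even order for such arrangements, so
we claim no novelty for the first assertion of Theorem
\ref{thm-main} (iii). We include a proof of it.

Several of our tools have precedents. Lemma \ref{lem-cover} (b) is the
known purity of the nontrivial eigenspaces (see \cite{dp}). The
relations \eqref{eq-weights} resemble the axioms of a multinet
\cite{fy}. Proposition \ref{prop-count} refines Melchior's inequality
\cite{mel}. Counting edges between double points for such a purpose is
a known device (see, for example, \cite{shn}), and the new input here
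comes from periods. Proposition \ref{prop-two} is related to the
nonexistence of real $4$-nets (see \cite{cf} and \cite{ty}). It uses
the existence of two-colored triangles (see \cite{blswz}), which we
prove by Kelly's minimal distance argument.
\end{say}

The paper is arranged as follows. Section \ref{sec2} sets up the
chambers and the cyclic covers. In Section \ref{sec3}, we show that a
nonzero eigenform must be nontrivial over many multiple points. In
Section \ref{sec4}, we bound the number of such points from above by
looking at the chambers. The two bounds are incompatible for $d\geq5$.
Section \ref{sec5} treats even orders by means of colorings of the
lines. Theorem \ref{thm-main} is proved in Section \ref{sec6}.

\begin{conventions}
From now on, $\A$ is an essential real arrangement of $n$ lines, and
$f$ has real coefficients. Cohomology has complex coefficients unless
others are indicated. A {\em multiple point} is a point $p$ lying on
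$m_p\geq2$ lines of $\A$. Sums over $p$ run over multiple points.
\end{conventions}

\section{Preliminaries}\label{sec2}

This section collects the notation for the real picture and for the
cyclic covers.

\begin{say}[Chambers and corners]\label{say-chambers}
The lines of $\A$ cut $\PP^2(\R)$ into vertices, edges, and {\em
chambers}. Since $\A$ is essential, each chamber $C$ is a convex
polygon with $k_C\geq3$ sides. A {\em corner} is a pair of a chamber
and one of its vertices. There are $2m_p$ corners at $p$. Counting
pairs of lines gives
\begin{equation}\label{eq-pairs}
\sum_p m_p(m_p-1)=n(n-1).
\end{equation}
The number of edges is $\sum_p m_p=\frac12\sum_C k_C$, so Euler's
formula reads
\begin{equation}\label{eq-euler}
\sum_C(k_C-3)=t_2-3-\sum_{m_p\geq3}(m_p-3).
\end{equation}
\end{say}

\begin{say}[Cyclic covers]\label{say-cover}
Fix a divisor $d>1$ of $n$. Let $U$ be the complement of $\A$ in
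$\PP^2(\C)$. The quotient $Y^\circ=F/\mu_{n/d}$ is the cyclic cover
$z^d=f$ of $U$, where $z$ takes values in $\mathcal O(n/d)$. Let $h$ be
the deck transformation $z\mapsto e^{2\pi\sqrt{-1}/d}z$. Every
primitive $d$-th root of unity has multiplicity $e_d$ as an eigenvalue
of $h$ on $H^1(Y^\circ)$.

Let $X$ be the blow-up of $\PP^2(\C)$ at all multiple points. We write
$E_p$ for the exceptional curves, $\widetilde\ell$ for the strict
transform of $\ell\in\A$, and $H$ for the class of a general line. Let
$\pi\colon Y\to X$ be the normalization of $X$ in $Y^\circ$. It has
only cyclic quotient singularities. Complex conjugation of the
coordinates and of $z$ defines an antiholomorphic involution $\sigma$
of $Y$, with $\sigma h\sigma=h^{-1}$.
\end{say}

\begin{lem}\label{lem-cover}
The following assertions hold.
\begin{itemize}
\item[(a)] The curves $\pi^{-1}(\widetilde\ell)$ and $\pi^{-1}(E_p)$
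are irreducible, and $h$ fixes $\pi^{-1}(\widetilde\ell)$ pointwise.
If $d\nmid m_p$, then a nontrivial power of $h$ fixes $\pi^{-1}(E_p)$
pointwise.
\item[(b)] For $\lambda\ne1$, the $\lambda$-eigenspaces of $h$ on
$H^1(Y)$ and $H^1(Y^\circ)$ coincide. The invariant part of $H^1(Y)$
is zero.
\end{itemize}
\end{lem}

\begin{proof}
Along the boundary, $Y$ is locally the normalization of $z^d=x$,
$z^d=y^{m_p}$, or $z^d=xy^{m_p}$. Here $x$ and $y$ are local equations
of $\widetilde\ell$ and $E_p$. This gives the assertions on fixed
points and the irreducibility of $\pi^{-1}(\widetilde\ell)$. In the
last model there is one point over the origin, and the curve over
$\{y=0\}$ has one branch there. Every component of $\pi^{-1}(E_p)$
passes through that point, so there is only one component.

Since $Y$ is a rational homology manifold, $H^1(Y)$ injects into
$H^1(Y^\circ)$. Residues embed the cokernel equivariantly into the
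vector space with basis the components of $Y\setminus Y^\circ$. By (a),
$h$ acts trivially on that space. Finally, $H^1(Y)^h=H^1(X)=0$.
\end{proof}

\begin{say}[Eigenforms]\label{say-forms}
The singularities of $Y$ are rational. Hence the Albanese map of a
resolution descends to a morphism $\phi\colon Y\to A$, and
$H^1(A)\simeq H^1(Y)$. We normalize $\phi$ so that the point over some
real point of some $\widetilde\ell$ is sent to $0$. That point is
fixed by $h$ and $\sigma$. Thus both act on $A$ as group
automorphisms, and $\phi$ is equivariant. The fixed subgroup $A^h$ is
finite by Lemma \ref{lem-cover} (b). Therefore each curve
$\pi^{-1}(\widetilde\ell)$ is mapped to a single point, which we
denote by $\phi(\ell)\in A^h$.

For $a=k/d$ with $0<k<d$ and $\gcd(k,d)=1$, put
$$
V_a=\{\alpha\in H^0(A,\Omega^1_A)\mid
h^*\alpha=e^{2\pi\sqrt{-1}a}\alpha\}.
$$
By the Hodge decomposition, for every such $a$ we have
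\begin{equation}\label{eq-ed}
e_d=\dim V_a+\dim V_{1-a}.
\end{equation}
\end{say}

\begin{defn}[Active points]\label{def-active}
A multiple point $p$ is {\em active} for $\alpha\in V_a$ if the
pull-back of $\alpha$ to $\pi^{-1}(E_p)$ is nonzero. Otherwise it is
{\em inactive}.
\end{defn}

Take real affine coordinates $(x,y)$ centered at $p$. Let $f_p(x,y)$
be the product of the linear forms of the lines through $p$.

\begin{lem}\label{lem-local}
Let $p$ be active for $\alpha\in V_a$. Then $d\mid m_p$, and the
pull-back of $\alpha$ to $\pi^{-1}(E_p)$ is
$$
g(x,y)\,f_p(x,y)^{a-1}(x\,dy-y\,dx),
$$
where $g$ is a nonzero binary form of degree $m_p(1-a)-2$. In
particular, $m_p(1-a)\geq2$ and $m_p\geq3$.
\end{lem}

\begin{proof}
No nontrivial power of $h$ fixes $\alpha$, so $d\mid m_p$ by Lemma
\ref{lem-cover} (a). Then $\pi^{-1}(E_p)$ is the smooth curve
$w^d=f_p(x,y)$, and $h$ multiplies $w$ by $e^{2\pi\sqrt{-1}/d}$. A
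rational one-form on it with the eigenvalue of $\alpha$ can be written
as $g\,w^{k-d}(x\,dy-y\,dx)$. Here $g$ is a homogeneous rational
function of degree $m_p(1-a)-2$. This form is holomorphic exactly when
$g$ is a polynomial.
\end{proof}

\section{Intersection numbers of eigenforms}\label{sec3}

Here we use the equality $H^2(Y)^h=\pi^*H^2(X)$ in two ways. The first
gives a lower bound for the active points.

\begin{prop}\label{prop-lower}
Let $0\ne\alpha\in V_a$. Then every line of $\A$ contains an active
point, and
\begin{equation}\label{eq-lower}
\sum_{p\ \mathrm{active}}m_p\ \geq\ n+
\sum_{p\ \mathrm{inactive}}m_p(m_p-1).
\end{equation}
\end{prop}

\begin{proof}
The class of $\sqrt{-1}\,\phi^*(\alpha\wedge\overline\alpha)$ is real
and $h$-invariant. So it is the pull-back of a class
$$
P=b_0H-\sum_p b_pE_p\in H^2(X,\R).
$$
For an irreducible curve $\Gamma\subset X$, we have $P\cdot\Gamma\geq0$,
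with equality exactly when $\alpha$ pulls back to zero on
$\pi^{-1}(\Gamma)$. Hence $b_0>0$ and $b_p\geq0$, and $b_p>0$ exactly
at the active points. We also get $P\cdot\widetilde\ell=0$. Moreover
$P^2=0$, because the form $\alpha\wedge\overline\alpha$ has square zero.
Thus
\begin{equation}\label{eq-weights}
\sum_{p\in\ell}b_p=b_0\quad(\ell\in\A),
\qquad\qquad \sum_p b_p^2=b_0^2.
\end{equation}
The first relation shows that each line contains an active point.
Summing it over $\ell$ and using the Cauchy--Schwarz inequality, we
obtain
$$
nb_0=\sum_p m_pb_p\leq
b_0\Bigl(\sum_{p\ \mathrm{active}}m_p^2\Bigr)^{1/2}.
$$
So $\sum_{p\ \mathrm{active}}m_p^2\geq n^2$. Subtracting
\eqref{eq-pairs} gives \eqref{eq-lower}.
\end{proof}

The second use depends on the real structure.

\begin{prop}\label{prop-isotropic}
For all $u,v\in V_a$, the two-form $\phi^*(u\wedge v)$ vanishes on the
smooth locus of $Y$.
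\end{prop}

\begin{proof}
Since $\sigma h\sigma=h^{-1}$, the map
$\alpha\mapsto\overline{\sigma^*\alpha}$ is an antilinear involution
of $V_a$. Its fixed vectors span $V_a$ over $\C$. So we may assume that
$\sigma^*u=\overline u$ and $\sigma^*v=\overline v$. We omit $\phi^*$
from the notation.

The curves $E_p$ and a real line are defined over $\R$, and their
classes span $H^2(X)$. Hence complex conjugation acts on $H^2(X)$ by
$-1$. The class $[u\wedge\overline v]$ is $h$-invariant, so it comes
from $H^2(X)$. Therefore
$$
[u\wedge\overline v]=-\sigma^*[u\wedge\overline v]
=-[\overline u\wedge v]=[v\wedge\overline u].
$$
The form $u\wedge\overline v$ has square zero. It follows that
$\int_Y u\wedge\overline v\wedge v\wedge\overline u=0$. Up to sign,
this integral is the squared $L^2$-norm of $u\wedge v$.
\end{proof}

\section{Periods of corners}\label{sec4}

Throughout this section, we fix $0\ne\alpha\in V_a$. Our aim is
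Proposition \ref{prop-count}.

\begin{say}[Live corners]\label{say-live}
Let $C$ be a chamber, and let $\widehat C$ be its closure in $X(\R)$.
This is a closed disc. Its boundary consists of the $k_C$ sides of $C$
and of one arc in $E_p(\R)$ for each vertex $p$ of $C$. Choose a lift
$C\to Y^\circ$. It extends continuously to $\widehat C\to Y$, because
$\pi$ is finite and each point of $\widehat C$ has arbitrarily small
neighborhoods which meet $C$ in a connected set.

Compose this map with $\phi$, lift the result to the universal cover
of $A$, and apply the linear function whose differential is $\alpha$.
We obtain a continuous function on $\widehat C$. Its increment along
the arc over $p$ is the {\em period} of the corner $(C,p)$. The period
is well defined up to a root of unity. We call the corner {\em live}
if its period is nonzero. Let $L_p$ be the number of live corners at
$p$.
\end{say}

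\begin{lem}\label{lem-live}
No chamber has exactly one live corner. If $p$ is inactive, then
$L_p=0$. If $p$ is active, then $L_p\geq2am_p+4$.
\end{lem}

\begin{proof}
The function of \ref{say-live} is constant on each side of $C$, since
$\phi$ contracts the curves $\pi^{-1}(\widetilde\ell)$. So the periods
of the corners of $C$ add up to zero. This proves the first assertion.
The second follows from Definition \ref{def-active}.

Let $p$ be active, and consider a corner at $p$ occupying the sector
$\theta_1<\theta<\theta_2$. By Lemma \ref{lem-local}, its period is a
nonzero multiple of
$$
\int_{\theta_1}^{\theta_2}g(\cos\theta,\sin\theta)\,
|f_p(\cos\theta,\sin\theta)|^{a-1}\,d\theta.
$$
Let $g_0$ be the real or the imaginary part of $g$, chosen to be
nonzero. If the period vanishes, then $g_0$ has a zero in the open
sector. The form $g_0$ vanishes on at most $m_p(1-a)-2$ lines through
the origin, and these meet at most $2m_p(1-a)-4$ open sectors. The
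remaining corners at $p$ are live.
\end{proof}

\begin{prop}\label{prop-count}
We have
\begin{equation}\label{eq-count}
\sum_{p\ \mathrm{active}}(48-8m_p-L_p)\ \geq\ 4n+48.
\end{equation}
\end{prop}

\begin{proof}
Call an edge {\em plain} if both of its endpoints are double points.

\begin{claim}
The two chambers adjacent to a plain edge are not both triangles.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that they are. Let the edge lie on $\ell$, and let $\ell_1$
and $\ell_2$ be the other lines through its endpoints. The two
triangles and the edge together fill a component of
$\PP^2(\R)\setminus(\ell_1\cup\ell_2)$. Every line missing
$\ell_1\cap\ell_2$ meets this component. Hence all lines of $\A$ other
than $\ell$ pass through $\ell_1\cap\ell_2$, and $\ell$ contains only
double points. This contradicts Proposition \ref{prop-lower} and Lemma
\ref{lem-local}.
\end{proof}

Give the charge $2$ to each corner at a double point, $-1$ to each
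live corner, and $-2$ to every other corner. This is consistent, since
double points are inactive. The total charge is
$$
8t_2-\sum_{m_p\geq3}(4m_p-L_p).
$$
Each chamber collects the charges of its corners. Then each triangle
passes the charge $2$ across each of its plain sides. By the Claim, no
triangle receives anything.

We check that a chamber $C$ now has charge at most $16(k_C-3)$. If
$k_C\geq4$, its charge is at most $2k_C+2k_C\leq16(k_C-3)$. A triangle
with three double vertices has charge $6-6=0$. If a triangle has
exactly two double vertices, then its third corner is not live by
Lemma \ref{lem-live}, and its charge is $4-2-2=0$. A triangle with at
most one double vertex has charge at most $2-1-1=0$.

By \eqref{eq-euler}, we obtain
$$
8t_2-\sum_{m_p\geq3}(4m_p-L_p)
\leq16\Bigl(t_2-3-\sum_{m_p\geq3}(m_p-3)\Bigr).
$$
Equivalently,
$$
8t_2\geq48+\sum_{m_p\geq3}(12m_p-48+L_p).
$$
We have $4m(m-1)\geq48-12m$ for $m\geq3$, and $L_p=0$ at inactive
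points. Therefore
$$
4\sum_{p\ \mathrm{inactive}}m_p(m_p-1)
\geq48+\sum_{p\ \mathrm{active}}(12m_p-48+L_p).
$$
By \eqref{eq-lower}, the left-hand side is at most
$4\sum_{p\ \mathrm{active}}m_p-4n$. This gives \eqref{eq-count}.
\end{proof}

\begin{rem}\label{rem-equality}
For the six lines of Example \ref{ex-quad}, the four triple points are
active, and $L_p=6$ at each of them. Both sides of \eqref{eq-count}
equal $72$.
\end{rem}

\section{Colorings of the lines}\label{sec5}

In this section, $d$ is even. Then $n$ is even, so $f$ has a
well-defined sign on each chamber. Chambers sharing an edge have
opposite signs.

\begin{defn}\label{def-coloring}
A {\em positive} (resp.~{\em negative}) {\em coloring} is a
nonconstant map $\A\to\Z/2\Z$ which is constant on the set of side
lines of each positive (resp.~negative) chamber.
\end{defn}

We first produce colorings from the Albanese variety.

\begin{lem}\label{lem-generate}
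The points $\phi(\ell)$, $\ell\in\A$, generate $A^h$.
\end{lem}

\begin{proof}
Write $A=W/\Lambda$, and lift $\phi$ to a map from the universal cover
of $U$ to $W$. This lift is equivariant for an action of $\pi_1(U)$ on
$W$ by affine maps $w\mapsto h^jw+v$ with $v\in\Lambda$. Every
translation by an element of $\Lambda$ occurs, because
$\pi_1(Y^\circ)\to\Lambda$ is surjective.

Let $S\subset W$ be the inverse image of the subgroup generated by the
points $\phi(\ell)$. It is $h$-stable, and $(1-h)S\subset\Lambda$. A
meridian of $\ell$ acts with linear part $h^{\pm1}$ and fixes a point
of $W$ over $\phi(\ell)$. So its translation part lies in $(1-h)S$.
The meridians generate $\pi_1(U)$, hence $(1-h)S=\Lambda$. Since $1-h$
is invertible on $W$, we get $S/\Lambda=A^h$.
\end{proof}

Put $\sigma_+=\sigma$ and $\sigma_-=h\sigma$. A {\em character} of $A$
means a continuous homomorphism $A\to\R/\Z$.

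\begin{lem}\label{lem-character}
Assume that $2A^h=0$. Let $u$ be a character which is nonzero on $A^h$
and satisfies $u\circ\sigma_+=-u$ {\em(}resp.~$u\circ\sigma_-=-u${\em)}.
Then
$$
\ell\longmapsto u(\phi(\ell))\in\tfrac12\Z/\Z
$$
is a positive {\em(}resp.~negative{\em)} coloring.
\end{lem}

\begin{proof}
One of the points $\phi(\ell)$ is $0$, so the map is nonconstant by
Lemma \ref{lem-generate}. A positive chamber has the lift
$z=|f|^{1/d}$, which is fixed pointwise by $\sigma_+$. A negative
chamber has the lift $z=e^{\pi\sqrt{-1}/d}|f|^{1/d}$, which is fixed
pointwise by $\sigma_-$. On the closure of the relevant lift,
$u\circ\phi$ is continuous and takes values in $\frac12\Z/\Z$. So it
is constant there. This closure meets $\pi^{-1}(\widetilde\ell)$ for
each side line $\ell$ of the chamber.
\end{proof}

The rest of the section is elementary plane geometry.

\begin{lem}\label{lem-triangle}
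Let $\B$ be an essential real arrangement whose lines are colored with
two colors, both of which are used. Then some chamber of $\B$ is a
triangle with sides of both colors.
\end{lem}

\begin{proof}
Choose a Euclidean chart containing all multiple points of $\B$. In
this chart no two lines are parallel. Call a triangle bounded by three
lines of $\B$ {\em mixed} if its sides have both colors. Its two sides
of the same color are its {\em legs}, their common vertex is its {\em
apex}, and the third side is its {\em base}. Its {\em height} is the
distance from the apex to the line of the base.

Mixed triangles exist, because $\B$ is essential. Among those of least
height $\eta$, choose one of least area, and call it $T$. Let $x$ be
its apex and $b$ the line of its base. We show that no line $m\in\B$
meets the interior of $T$. Suppose that $m$ does.

Assume first that $m$ has the color of the legs. If $x\in m$, then $m$
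cuts off a mixed triangle of height $\eta$ and smaller area. Otherwise
$m$ crosses a leg at an interior point of that leg. This point is the
apex of a mixed triangle with base on $b$ and height less than $\eta$.

Assume next that $m$ has the color of $b$. If $m$ meets the open base,
let $y$ be the intersection point. If not, $m$ strictly separates $x$
from the open base, and we let $y$ be any point of the open base. Let
$o$ be the foot of the perpendicular from $x$ to $b$.

If $m$ meets the segment $[o,y]$ at a point $w$, choose an endpoint
$z$ of the base with $w\in[o,z)$. Then
$$
0<\dist(w,xz)\leq\dist(o,xz)<\eta,
$$
where $xz$ denotes the line through $x$ and $z$. So $m$, $b$, and $xz$
bound a mixed triangle of smaller height. If $m$ misses $[o,y]$, then
it strictly separates $x$ from $o$. Thus $0<\dist(x,m)<\eta$, and $m$
bounds a mixed triangle of smaller height with the lines of the legs.

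Each case contradicts the choice of $T$.
\end{proof}

\begin{prop}\label{prop-two}
The arrangement $\A$ cannot have both a positive coloring and a
negative coloring.
\end{prop}

\begin{proof}
Suppose that $\epsilon_+$ and $\epsilon_-$ are such colorings. Give
each line the color $(\epsilon_+,\epsilon_-)\in(\Z/2\Z)^2$. Call two
colors {\em opposite} if they differ in both coordinates. Two sides of
one chamber never have opposite colors.

Some two lines have opposite colors. Indeed, take two lines on which
$\epsilon_+$ differs. If $\epsilon_-$ agrees on them, then any line
with the other value of $\epsilon_-$ is opposite to one of the two.
Fix a pair of opposite colors which occur, and let $\B\subset\A$
consist of the lines with these colors. The two remaining colors are
opposite to each other.

\begin{claim}
A line of $\A\setminus\B$ meets a line of $\B$ only at a multiple
point of $\B$.
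\end{claim}

\begin{proof}[Proof of Claim]
Let $\ell_0,\ldots,\ell_{m-1}$ be the lines through a multiple point,
in cyclic order. Suppose that only $\ell_0$ belongs to $\B$.
Consecutive lines are sides of a common chamber, so
$\ell_1,\ldots,\ell_{m-1}$ all have the same color. This color differs
from that of $\ell_0$ in one coordinate, say in $\epsilon_+$. Consider
the two chambers adjacent to an edge of $\ell_0$ ending at the point.
One has a side on $\ell_1$, and the other has a side on $\ell_{m-1}$.
So neither is positive. This is impossible, since they share an edge.
\end{proof}

If the lines of $\B$ had a common point, the Claim would force all
lines of $\A$ through it. Hence $\B$ is essential. By Lemma
\ref{lem-triangle}, it has a triangular chamber $T$ with sides of
opposite colors. A line of $\A\setminus\B$ entering $T$ would cross an
open side of $T$, against the Claim. So $T$ is a chamber of $\A$, a
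contradiction.
\end{proof}

\begin{prop}\label{prop-sharp}
If $\A$ has a sharp pair, then it has neither a positive nor a
negative coloring.
\end{prop}

\begin{proof}
After replacing $f$ by $-f$ if necessary, suppose that there is a
negative coloring. We first note a parity rule. At a point of odd
multiplicity, opposite sectors have opposite signs, so all lines
through the point have one color. At a point of even multiplicity, the
negative sectors divide the lines into pairs of equal color. Thus, at
a point where both colors occur, each occurs an even number of times.

Let $\ell',\ell''$ be a sharp pair, and put $q=\ell'\cap\ell''$. In a
suitable affine chart, the component in Definition \ref{def-sharp} is
a strip between $\ell'$ and $\ell''$. The lines not passing through
$q$ cross the strip without meeting each other inside it. Call them
$\ell_1,\ldots,\ell_r$ from left to right. We have $r\geq1$, so no
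line of $\A$ through $q$ enters the strip. The strip is therefore
divided into chambers $C_0,\ldots,C_r$ of alternating signs. Each has
a side on $\ell'$ or on $\ell''$, and $C_0$ and $C_r$ have sides on
both.

Suppose that $\ell'$ and $\ell''$ have the same color. Each $\ell_i$
bounds a negative chamber in the strip, so it has this color too. Each
line through $q$ bounds some negative chamber, and that chamber also
has a side on some $\ell_i$. The coloring is then constant, which is
absurd.

So $\ell'$ and $\ell''$ have different colors. Then $C_0$ and $C_r$
are positive, and $r$ is even. Each negative chamber $C_{2j-1}$ is a
triangle with its base on one of $\ell',\ell''$ and its apex on the
other. Its side lines $\ell_{2j-1}$ and $\ell_{2j}$ have the color of
its base. Call a maximal run of consecutive negative triangles with a
common apex a {\em fan}.

Consider a fan with apex $x$, say on $\ell'$. Its lines have the color
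of $\ell''$. By the parity rule, some $\ell_i$ with the color of
$\ell'$ passes through $x$. The indices of the lines through $x$ form
an interval. This interval cannot contain both indices of a triangle
with base on $\ell'$. Hence $\ell_i$ is the line immediately to the
left or to the right of the fan. We say that the fan {\em leans} in
that direction. In either case, the neighboring fan in that direction
has its apex on $\ell''$.

Every fan leans in at least one direction. The first cannot lean left,
and the last cannot lean right. So two consecutive fans lean toward
each other. The two adjacent lines between them then pass through both
apexes. These are distinct points, and we have a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec6}

It remains to apply the preceding sections to each value of $d$.

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-count}, every nonzero $\alpha\in V_a$ has an
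active point $p$ with
\begin{equation}\label{eq-small}
8m_p+L_p<48.
\end{equation}
In particular, $m_p\leq5$.

\begin{step}[$d\geq5$]
For $d\geq6$, inequality \eqref{eq-small} contradicts $d\mid m_p$.
Let $d=5$, and let $a$ be $2/5$ or $3/5$. Then $m_p=5$, and $L_p\geq8$
by Lemma \ref{lem-live}. This again contradicts \eqref{eq-small}.
Thus $V_{2/5}=V_{3/5}=0$. By \eqref{eq-ed}, $e_d=0$ for all $d\geq5$.
\end{step}

\begin{step}[$d=2$]
Suppose that $e_2\ne0$. Then $A\ne0$ and $h=-1$ on $A$, so $A^h$ is
the group of $2$-torsion points. Each of $\sigma_+$ and $\sigma_-$ is
an antiholomorphic involution of $A$. Hence each negates a nonzero
character, which we may take to be primitive in the character lattice.
A primitive character is nonzero on the $2$-torsion. By Lemma
\ref{lem-character}, $\A$ has both a positive and a negative coloring.
This contradicts Proposition \ref{prop-two}, and (i) is proved.
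\end{step}

\begin{step}[$d=3$ or $4$]\label{step-three}
For $a=1-1/d$, Lemma \ref{lem-local} gives $m_p\geq2d\geq6$ at every
active point. So $V_{1-1/d}=0$ by \eqref{eq-small}. Since $e_2=0$, the
eigenvalue $-1$ does not occur on $H^1(Y)$. It follows that
$$
H^0(A,\Omega^1_A)=V_{1/d},\qquad \dim A=e_d.
$$
Suppose that $e_d\geq2$. By Proposition \ref{prop-isotropic}, the
image $B=\phi(Y)$ is a curve. When the Albanese image of a surface is
a curve, it is smooth and its genus is the irregularity (see
\cite[Chapter V]{beauville}). Thus $B$ has genus $e_d\geq2$, and $h$
acts on $H^0(B,\Omega^1_B)$ as the scalar $e^{2\pi\sqrt{-1}/d}$. So
$h$ acts trivially on the canonical image of $B$. The canonical map
has degree at most two, hence $h^2$ is the identity on $B$. This is
impossible for $d\geq3$, and (ii) is proved.
\end{step}

\begin{step}[$d=4$]
Suppose that $e_4\ne0$. By Step \ref{step-three}, $A$ is an elliptic
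curve, $h^2=-1$ on $A$, and $V_{1/4}\ne0$.

We apply \eqref{eq-count} to a generator of $V_{1/4}$. An active point
with $m_p=4$ has $L_p\geq6$, so it contributes at most $10$. The other
active points have $m_p\geq8$ and contribute negative terms. Hence
$10t_4\geq4n+48$, that is, $5t_4\geq2n+24$.

Finally, identify the character lattice of $A$ with $\Z[\sqrt{-1}]$,
so that $h$ acts as $\sqrt{-1}$. The involutions $\sigma_+$ and
$\sigma_-$ act as $u\mapsto\eta\overline u$ and
$u\mapsto\pm\sqrt{-1}\,\eta\overline u$ for some unit $\eta$. One of
them is therefore $u\mapsto\pm\overline u$, and it negates a unit $u$.
A unit is not divisible by $1-h$, so $u$ is nonzero on $A^h$, which is
a group of order two. By Lemma \ref{lem-character}, $\A$ has a
positive or a negative coloring. By Proposition \ref{prop-sharp}, it
has no sharp pair.
\end{step}
This proves (iii) and completes the proof.
\end{proof}

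\begin{thebibliography}{BLSWZ}

\bibitem[BS]{bs}
P.~Bailet, S.~Settepanella,
Homology graph of real arrangements and monodromy of Milnor fiber,
Adv. in Appl. Math. \textbf{90} (2017), 46--85.

\bibitem[B]{beauville}
A.~Beauville, {\em Complex algebraic surfaces}, second edition,
London Math. Soc. Student Texts, \textbf{34}, Cambridge University
Press, Cambridge, 1996.

\bibitem[BLSWZ]{blswz}
A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, G.~M.~Ziegler,
{\em Oriented matroids}, second edition, Cambridge University Press,
Cambridge, 1999.

\bibitem[CF]{cf}
R.~Cordovil, D.~Forge,
A note on Tutte polynomials and Orlik--Solomon algebras,
European J. Combin. \textbf{24} (2003), 1081--1087.

\bibitem[DP]{dp}
A.~Dimca, \c{S}.~Papadima,
Finite Galois covers, cohomology jump loci, formality properties, and
multinets, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{10} (2011),
253--268.

\bibitem[FY]{fy}
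M.~Falk, S.~Yuzvinsky,
Multinets, resonance varieties, and pencils of plane curves,
Compos. Math. \textbf{143} (2007), 1069--1088.

\bibitem[L]{lib}
A.~Libgober,
Eigenvalues for the monodromy of the Milnor fibers of arrangements,
{\em Trends in singularities}, 141--150, Birkh\"auser, Basel, 2002.

\bibitem[M]{mel}
E.~Melchior, \"Uber Vielseite der projektiven Ebene,
Deutsche Math. \textbf{5} (1941), 461--475.

\bibitem[PS]{ps}
\c{S}.~Papadima, A.~I.~Suciu,
The Milnor fibration of a hyperplane arrangement: from modular
resonance to algebraic monodromy,
Proc. Lond. Math. Soc. (3) \textbf{114} (2017), 961--1004.

\bibitem[S]{shn}
I.~N.~Shnurnikov,
A $t_k$ inequality for arrangements of pseudolines,
Discrete Comput. Geom. \textbf{55} (2016), 284--295.

\bibitem[TY]{ty}
M.~Torielli, M.~Yoshinaga,
Resonant bands, Aomoto complex, and real $4$-nets,
J. Singul. \textbf{11} (2015), 33--51.

\bibitem[XY]{xy}
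B.~Xie, C.~Yu,
Homology of local systems on real line arrangement complements,
preprint (2025).

\bibitem[Y1]{y1}
M.~Yoshinaga, Milnor fibers of real line arrangements,
J. Singul. \textbf{7} (2013), 220--237.

\bibitem[Y2]{y2}
M.~Yoshinaga,
Resonant bands, local systems and Milnor fibers of real line
arrangements, {\em Combinatorial methods in topology and algebra},
Springer INdAM Ser., \textbf{12}, Springer, Cham, 2015.

\bibitem[Y3]{y3}
M.~Yoshinaga,
Double coverings of arrangement complements and $2$-torsion in Milnor
fiber homology, Eur. J. Math. \textbf{6} (2020), 1097--1109.

\end{thebibliography}
\end{document}
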